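\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\vp}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Fourier interpolation with higher derivatives]{Fourier interpolation
formulas with derivatives of higher order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cohn, Kumar, Miller, Radchenko and Viazovska asked whether a radial Schwartz
function on $\R^d$ is determined by the derivatives of order less than $k$ of
the function and of its Fourier transform at the radii $\sqrt{kn}$. The known
formulas, with $k=1$ and $k=2$, rest on modular forms, but for $k\ge3$ the
relevant group is not discrete. We answer the question affirmatively for $k=3$
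in all even dimensions $d\geq24$, and for $k=4$ in all sufficiently large
dimensions. In the smaller dimensions (even ones if $k=3$), finitely many
additional samples suffice. For arbitrary $k$ and $d$ we obtain a formula of the
same kind for functions which, along with their Fourier transforms, decay like
$\exp(-10k\log^2|x|)$. We also show that the samples satisfy only finitely many
independent linear relations.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}
Formulas that recover a function from samples of itself and of its Fourier
transform connect harmonic analysis with modular forms and with sphere packing.
We normalize the Fourier transform on $\R^d$ by
\begin{equation*}
\widehat f(\xi):=\int_{\R^d}f(x)e^{-2\pi i\langle x,\xi\rangle}\,dx .
\end{equation*}
A radial function $f$ is also viewed as a function of $r=|x|$, and $f^{(j)}(r)$
denotes its $j$th derivative in $r$.

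Radchenko and Viazovska \cite{rv} showed that every even Schwartz function on
$\R$ satisfies
\begin{equation*}
f(x)=\sum_{n=0}^{\infty}\left(a_n(x)f(\sqrt n)+\widehat{a}_n(x)\widehat f(\sqrt n)\right)
\end{equation*}
with certain fixed functions $a_n$. For radial functions in higher dimensions,
see \cite{brs,stoller}. In their proof of the universal optimality of $E_8$ and
the Leech lattice, Cohn, Kumar, Miller, Radchenko and Viazovska \cite{ckmrv}
found, for $d=8$ and $d=24$, a formula which uses only the radii $\sqrt{2n}$ but
involves $f'$ and $\widehat f\,'$ as well. They asked whether the pattern
continues \cite[Section 7]{ckmrv}:

\textit{Let $d$ and $k$ be positive integers. Do the numbers
$f^{(j)}(\sqrt{kn})$ and $\widehat f^{(j)}(\sqrt{kn})$, where $n\ge0$ and
$0\le j<k$, determine a radial Schwartz function $f$ on $\R^d$?}

To see what changes at $k=3$, put $w:=d/2$ and recall that for $\Im\tau>0$,
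\begin{equation}\label{gauss}
e^{\pi i\tau|x|^2}\quad\text{has the Fourier transform}\quad
(-i\tau)^{-w}e^{\pi i(-1/\tau)|\xi|^2}.
\end{equation}
When it is tested on these Gaussians, an interpolation formula becomes a system
of functional equations for the maps $\tau\mapsto\tau+2/k$ and
$\tau\mapsto-1/\tau$. For $k=1$ and $k=2$ these maps generate the theta group
and the modular group, and the equations are solved by integrals of modular
forms. For $k\ge3$ the group is not discrete \cite{hecke}. The analytic method
of Kulikov, Nazarov and Sodin \cite{kns} needs no group, but it requires nodes
that are denser than $\sqrt n$. Counted with multiplicity, the nodes $\sqrt{kn}$
have exactly the density of $\sqrt n$, which is the critical one \cite{kulikov}.
We know of no published interpolation formula with these nodes for any $k\geq3$.

Our formulas have the shape
\begin{align}\label{formula}
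f(x)&=\sum_{n=1}^{\infty}\sum_{j=0}^{k-1}\left(a_{n,j}(x)f^{(j)}(\sqrt{kn})
+\tilde a_{n,j}(x)\widehat f^{(j)}(\sqrt{kn})\right)\nonumber\\
&\quad+\sum_{i=1}^{m}\left(b_i(x)f(r_i)+\tilde b_i(x)\widehat f(r_i)\right),
\qquad x\in\R^d.
\end{align}
Here the radii $r_1,\dots,r_m$ depend only on $k$ and $d$, the coefficients do
not depend on $f$, and the series converges absolutely. The first result concerns
the full Schwartz space.

\begin{theorem}\label{schwartz}
Let $k=3$ and $d$ be even, or let $k=4$ and $d\ge1$ be arbitrary. There is a
formula \eqref{formula}, with coefficients of polynomial growth in $n$, which
holds for every radial Schwartz function on $\R^d$. One can take $m=0$ if $k=3$
and $d\ge24$, and also if $k=4$ and $d$ is sufficiently large.
\end{theorem}

In terms of the question above, this says the following.

\begin{corollary}\label{unique}
For $k$ and $d$ as in Theorem \textup{\ref{schwartz}}, the radial Schwartz
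functions $f$ such that $f$ and $\widehat f$ vanish to order $k$ at every
$\sqrt{kn}$, $n\ge1$, form a finite-dimensional space. This space is zero if
$k=3$ and $d\geq24$ is even, and if $k=4$ and $d$ is sufficiently large.
\end{corollary}

With a little more decay, all orders and all dimensions can be treated.

\begin{theorem}\label{general}
Let $k\ge3$ and $d\ge1$. There is a formula \eqref{formula}, with
$a_{n,j}(x)$ and $\tilde a_{n,j}(x)$ of size $O_x(\exp(\frac94k\log^2n))$, which
holds for every radial Schwartz function on $\R^d$ satisfying
\begin{equation}\label{decay}
|f(x)|+|\widehat f(x)|=O\left(\exp(-10k\log^2|x|)\right)\qquad(|x|\to\infty).
\end{equation}
One can take $m=0$ if $d$ is sufficiently large in terms of $k$.
\end{theorem}

For example, \eqref{decay} holds whenever $f$ and $\widehat f$ are
$O(\exp(-|x|^\alpha))$ for some $\alpha>0$. Our last theorem shows that the
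samples in \eqref{formula} are essentially independent of one another.

\begin{theorem}\label{relations}
Let $k\ge3$ and $d\ge1$. Consider the complex arrays $c_{n,j},\tilde c_{n,j}$ of
size $O(\exp(n^{1/4}))$ such that
\begin{equation*}
\sum_{n=1}^{\infty}\sum_{j=0}^{k-1}\left(c_{n,j}f^{(j)}(\sqrt{kn})
+\tilde c_{n,j}\widehat f^{(j)}(\sqrt{kn})\right)=0
\end{equation*}
for all $f(x)=e^{\pi i\tau|x|^2}$ with $\Im\tau>0$. They form a
finite-dimensional space.
\end{theorem}

In particular, for each $x$, the coefficients in Theorems \ref{schwartz} and
\ref{general} are unique up to finitely many parameters.

\textbf{Remark 1.} The question is answered completely only in the cases listed
in the last sentence of Corollary \ref{unique}. In all other cases we need
finitely many extra samples, or the hypothesis \eqref{decay}, or both. No sample
at the origin is used anywhere.

We study the integrals of $f$ against $e^{\pi it|x|^2}$ for \emph{real} $t$. The
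idea of deducing Fourier uniqueness from the dynamics of $t\mapsto-1/t$ and a
translation is due to Hedenmalm and Montes-Rodr\'iguez \cite{hm}, and it was
applied to the nodes $\sqrt n$ in \cite{bhmrv}. Our estimates, in which the
highest derivative is contracted and the lower ones contribute a compact error,
are of the type used for transfer operators by Lasota and Yorke \cite{ly}. The
main difficulty is that there is no contraction at $t=\pm1$, and that for
$k\ge3$ the resulting loss of regularity is fed back to these two points. In
Theorem \ref{general} the loss is absorbed by \eqref{decay}. In Theorem
\ref{schwartz} it is removed by an algebraic cancellation.

Section \ref{prelim} reduces the interpolation formulas to an inequality.
Theorem \ref{schwartz} is proved in Section \ref{threefour}, and Theorems
\ref{general} and \ref{relations} in Section \ref{arbitrary}. Section \ref{cr}
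describes what our method leaves undecided.

\section{Preliminaries}\label{prelim}
From now on $k\ge3$. Constants denoted by $C$, and those implied by $O$, depend
only on $k$. Constants denoted by $C'$ may also depend on $d$ and on the order of
differentiation. None of them depends on $f$ unless this is indicated.

Let $\gamma(s)=(as+b)/(cs+e)$ with $ae-bc=1$. Where $cs+e>0$, induction on $N$
gives
\begin{equation}\label{deriv}
\frac{d^N}{ds^N}\,\frac{g(\gamma(s))}{(cs+e)^{w}}
=\sum_{j=0}^{N}\binom Nj(w+j)_{N-j}\,(-c)^{N-j}\,
\frac{g^{(j)}(\gamma(s))}{(cs+e)^{w+N+j}},
\end{equation}
with $(x)_l:=x(x+1)\cdots(x+l-1)$. The term $j=N$ carries the factor
$(c s+e)^{-\nu}$, where, here and below,
\begin{equation*}
\nu:=w+2N .
\end{equation*}
On an interval of given length we have the standard inequality
\begin{equation}\label{interp}
\|g\|_{C^j}\le C_L\|g\|_{C^0}^{1-j/L}\|g\|_{C^L}^{j/L}\qquad(0\le j\le L).
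\end{equation}

By an \emph{eigenfunction} we mean a real radial Schwartz function $f$ with
$\widehat f=\epsilon f$, $\epsilon=\pm1$. Write $f(x)=F(|x|^2)$ and define
\begin{equation*}
\vp(t):=\int_0^\infty F(u)u^{w-1}e^{\pi itu}\,du\quad(t\in\R),\qquad
M_j:=\max_{|t|\le1}|\vp^{(j)}(t)|.
\end{equation*}
Then $\vp$ is smooth and $\vp(-t)=\overline{\vp(t)}$. Since $\vp(t)$ is a fixed
multiple of $\int_{\R^d}f(x)e^{\pi it|x|^2}dx$, letting $\tau\to t$ in
\eqref{gauss} gives
\begin{equation}\label{inv}
\vp(\pm t)=\omega^{\pm1}t^{-w}\vp(\mp1/t)\quad(t>0),\qquad
\omega:=\epsilon e^{\pi id/4}.
\end{equation}
By \eqref{deriv}, it follows that
\begin{equation}\label{tail}
|\vp^{(N)}(t)|\le C'(1+|t|)^{-w-N}(M_0+\dots+M_N).
\end{equation}

Let $\T:=1+\frac2k\mathbb Z$ and $\T_0:=\T\cap(-1,1)$. Both sets are symmetric
about $0$, and $\T_0$ has $k-1$ elements. On the interval $I:=[0,1/k]$ put
\begin{equation*}
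\vp_t(s):=\vp(t+s),\qquad W_t:=\vp_{-t}-(-1)^k\vp_t\qquad(t\in\T).
\end{equation*}
Norms $\|\cdot\|$ (the supremum norm) and $\|\cdot\|_{C^j}$ are taken on $I$. If
$|r|\le1$, then
\begin{equation}\label{cover}
\text{$r$ or $-r$ equals $t+s$, with $t\in\T_0\cup\{-1\}$ and
$s=\operatorname{dist}(r,\T)\in I$.}
\end{equation}
Define an operator $P$ on $C^\infty(I)$ by $Pg(s):=(1+s)^{-w}g(s/(1+s))$. Its
powers are
\begin{equation*}
P^bg(s)=(1+bs)^{-w}g\left(\frac{s}{1+bs}\right).
\end{equation*}
By \eqref{inv}, $\vp_1=\omega P\vp_{-1}$. Hence
\begin{equation}\label{neutral}
W_1=(1-\kappa P)\vp_{-1},\qquad\text{where }\kappa:=(-1)^k\omega,\quad
\kappa^4=(-1)^d.
\end{equation}
Finally, let $p_0(t):=\prod_{t'\in\T_0}(t-t')$, and for $t_0\in\T_0$ let
$\ell_{t_0}(t):=(t-1)p_0(t)/(t-t_0)$. These polynomials have degree $k-1$. If
$p(-t)=(-1)^{k-1}p(t)$, as is the case for $p_0$, then
\begin{equation}\label{parity}
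p(t)\vp_t+p(-t)\vp_{-t}=p(-t)W_t .
\end{equation}

The samples of $f$ enter through the quantities
\begin{equation*}
\sigma_N:=\nu^k\pi^N\sum_{n=1}^\infty(kn)^{w+N}\sum_{j<k}|f^{(j)}(\sqrt{kn})| .
\end{equation*}

\begin{lemma}\label{poisson}
Let $w+N>k$, and let $p$ be a polynomial of degree less than $k$ with
coefficients $O(1)$. Then
\begin{equation*}
\sum_{t\in\T}p(t)\vp_t^{(N)}(s)=O(\sigma_N)\qquad(s\in I).
\end{equation*}
\end{lemma}
\begin{proof}
Let $G(u):=(\pi i)^Nu^{w+N-1}F(u)e^{\pi i(1+s)u}$ for $u>0$, and $G(u):=0$ for
$u\le0$. As $w+N>k$, we have $G\in C^{k-1}(\R)$. By Poisson summation,
\begin{equation*}
k\sum_{n\in\mathbb Z}G(u+kn)
=\sum_{h\in\mathbb Z}\vp^{(N)}(1+s+2h/k)\,e^{-2\pi ihu/k}.
\end{equation*}
By \eqref{tail}, this may be differentiated $l\le k-1$ times at $u=0$. The left
side is then $O(\sigma_N)$, by Leibniz's rule and because
$\sum_{j<k}|F^{(j)}(r^2)|\le C\sum_{j<k}|f^{(j)}(r)|$ for $r\ge1$. This proves
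the lemma for $p(t)=(t-1)^l$, and hence in general.
\end{proof}

For a sequence of weights $\rho_n>0$, put
\begin{equation*}
\|f\|_\rho:=\sup_{n\geq1,\ j<k}\rho_n|f^{(j)}(\sqrt{kn})| .
\end{equation*}

\begin{lemma}\label{reduction}
Let $\mathcal V$ be a space of radial Schwartz functions which is stable under
complex conjugation and the Fourier transform, and such that
$\rho_nf^{(j)}(\sqrt{kn})\to0$ for $f\in\mathcal V$ and $j<k$. Suppose that every
eigenfunction in $\mathcal V$ satisfies
\begin{equation}\label{goal}
M_0+M_1+M_2+M_3\le C'(\|f\|_\rho+M_0).
\end{equation}
Then a formula \eqref{formula} holds on $\mathcal V$, with
$\sum_{n,j}(|a_{n,j}(x)|+|\tilde a_{n,j}(x)|)/\rho_n<\infty$. If $M_0$ can be
omitted on the right of \eqref{goal}, one can take $m=0$.
\end{lemma}
\begin{proof}
By \eqref{tail}, $\vp''$ is integrable, and for $u>0$,
\begin{equation}\label{recover}
-2\pi^2u^{w+1}F(u)=\int_\R\vp''(t)e^{-\pi itu}\,dt,
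\end{equation}
while the integral vanishes for $u\le0$. Also $f(0)=\epsilon\int f$ is a
multiple of $\vp(0)$. So each value $f(x)$ is bounded by $M_0+M_1+M_2$ times a
constant depending on $x$ and $d$.

Let $r_1,r_2,\dots$ be dense in $(0,\infty)$. We claim that, for some $m$,
\begin{equation}\label{extra}
M_0\le C'\Big(\|f\|_\rho+\sum_{i\le m}|f(r_i)|\Big).
\end{equation}
Otherwise there is a sequence of eigenfunctions in $\mathcal V$, with the same
$\epsilon$ and with $M_0=1$, along which $\|f\|_\rho$ and each $f(r_i)$ tend to
$0$. By \eqref{goal}, a subsequence of the associated functions $\vp$ converges
in $C^2[-1,1]$. By \eqref{inv} and \eqref{tail}, it converges on $\R$ to a $C^2$
function $\vp_\infty$ which tends to $0$ at infinity, and the second derivatives
converge in $L^1(\R)$. By \eqref{recover}, the Fourier transform of
$\vp_\infty''$ vanishes on a dense set. Thus $\vp_\infty=0$, contradicting
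$M_0=1$.

By \eqref{goal} and \eqref{extra}, on each of the two eigenspaces $f(x)$ is a
bounded linear functional of the vector
$\big((\rho_nf^{(j)}(\sqrt{kn}))_{n,j},(f(r_i))_{i\le m}\big)\in c_0\oplus\R^m$.
By the Hahn--Banach theorem it is given by an element of $\ell^1\oplus\R^m$.
Applying this to the real and imaginary parts of $(f\pm\widehat f)/2$, we obtain
\eqref{formula}. Under the last hypothesis of the lemma, \eqref{extra} holds with
$m=0$.
\end{proof}

\section{Formulas of orders three and four on the Schwartz space}\label{threefour}
In this section $k$ and $d$ are as in Theorem \ref{schwartz}. Put $q:=3$ if
$k=3$, and $q:=2$ if $k=4$. Then $\T_0$ is $\{\pm1/q\}$ or $\{0,\pm1/q\}$
respectively, and $q\in\T$. We begin by solving an equation like
\eqref{neutral}.

\begin{lemma}\label{solve}
Let $g\in C^\infty(I)$, $z:=(1-P^8)g$ and $0<s\le1/k$. Then
\begin{enumerate}
\item[(i)] $|g^{(j)}(s)|\le C's^{-j}\|z\|_{C^{\max(j,1)}}$ for $j\ge0$;
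\item[(ii)] $|g^{(N)}(s)|\le s^{-1}\|z^{(N)}\|+C's^{-N}\|z\|_{C^{N-1}}$ if
$N\ne1$ and $\nu\ge2$, the last term being absent if $N=0$;
\item[(iii)] $\|g\|_{C^3}\le C'\|z\|_{C^5}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $w>0$, we have $P^bg(s)\to0$ as $b\to\infty$. So $g(s)=\sum_bP^bz(s)$,
where $b$ runs over $0,8,16,\dots$. With $s_b:=s/(1+bs)$, formula \eqref{deriv}
and the inequality $b\le(1+bs)/s$ give
\begin{equation}\label{terms}
|(P^bz)^{(j)}(s)|\le\frac{|z^{(j)}(s_b)|}{(1+bs)^{w+2j}}
+C'\sum_{l<j}\frac{s^{l-j}\,|z^{(l)}(s_b)|}{(1+bs)^{w+2l}}.
\end{equation}
For $\beta\ge3/2$ we have $\sum_b(1+bs)^{-\beta}\le1+1/(4s)\le1/s$. Moreover
$z(0)=0$, so that $|z(s_b)|\le s(1+bs)^{-1}\|z'\|$. Summing \eqref{terms} over
$b$ now proves (i) and (ii).

Next, $(1-P^8)s^j=8(w+j)s^{j+1}+\cdots$ and $z(0)=0$. Hence there is a polynomial
$\Pi$ of degree at most $3$, with coefficients bounded by $C'\|z\|_{C^4}$, such
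that $\tilde z:=z-(1-P^8)\Pi$ satisfies
$|\tilde z^{(l)}(s)|\le C's^{5-l}\|z\|_{C^5}$ for $l\le5$. For $j\le3$,
\eqref{terms} gives
$|(P^b\tilde z)^{(j)}(s)|\le C's^{5-j}(1+bs)^{-5}\|z\|_{C^5}$. As
$g-\Pi=\sum_bP^b\tilde z$, this proves (iii).
\end{proof}

The factor $s^{-1}$ in (ii) is the loss mentioned in the introduction. To prevent
it from accumulating, we estimate certain differences of the functions $\vp_t$
instead of these functions themselves. Define
\begin{equation*}
E(X):=\begin{cases}
1&\text{if $k=3$, or if $k=4$ and $\kappa=1$},\\
1-X&\text{if $k=4$, $d$ is even and $\kappa\ne1$},\\
1-X^2&\text{if $k=4$ and $d$ is odd},
\end{cases}
\end{equation*}
and $Q(X):=(1-\kappa X)E(X)$.

\begin{lemma}\label{divis}
The polynomial $E(X)$ divides $E(X^{q^2})$, and $Q(X)$ divides each of
\begin{equation*}
1-X^8,\qquad Q(X^{q^2}),\qquad E(X^{q^2})(1-\kappa^2X^{2q}).
\end{equation*}
\end{lemma}
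\begin{proof}
The roots of $Q$ are distinct eighth roots of unity. If $k=3$, the only root is
$\bar\kappa$. Since $d$ is even, $\kappa^4=1$, so $\bar\kappa$ is a root of
$1-\kappa X^9$ and of $1-\kappa^2X^6$. If $k=4$ and $\kappa=1$, use the fact that
$1-X$ divides $1-X^4$. In the other two cases $E(X^4)$ equals $1-X^4$ and $1-X^8$
respectively, and it is divisible by $Q$.
\end{proof}

Consider the finite family of functions
\begin{equation*}
y_t:=Q(P)\vp_t\quad(t\in\T_0\cup\{-1\}),\qquad y_*:=E(P)W_{1/q},
\end{equation*}
and let $Y_j$ be the largest of the norms $\|y^{(j)}\|$ over this family. By
Lemma \ref{divis}, $(1-P^8)\vp_t$ is a polynomial in $P$ applied to $y_t$. All the
polynomials in $P$ that occur below have degree and coefficients $O(1)$. Note also
that, by \eqref{deriv},
\begin{equation}\label{Pbound}
\|(Pg)^{(j)}\|\le\|g^{(j)}\|+C'\sum_{l<j}\|g^{(l)}\|.
\end{equation}

\begin{lemma}\label{main}
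Let $N=0$ or $N\ge6$, and suppose that $\nu\ge9$. Put $L:=\sigma_0$ if $N=0$, and
$L:=\sigma_N+\sigma_{N-1}+\sum_{j<N}Y_j$ otherwise. Then
\begin{equation*}
Y_N\le C(1+1/k)^{-\nu}Y_N+C'L .
\end{equation*}
\end{lemma}
\begin{proof}
Call $g\in C^\infty(I)$ \emph{small} if
\begin{equation*}
\|g^{(N)}\|\le C(1+1/k)^{-\nu}Y_N+C'L\qquad\text{and}\qquad
\|g^{(j)}\|\le C'L\quad(j<N).
\end{equation*}
By \eqref{Pbound}, $P$ preserves smallness. We show that each $y$ is small.

\emph{Step 1.} Let $|r|\le1$ and $\delta:=\operatorname{dist}(r,\T)>0$. By
\eqref{cover}, Lemma \ref{solve} and \eqref{Pbound},
\begin{equation}\label{inner}
|\vp^{(N)}(r)|\le C\delta^{-1}Y_N+C'\delta^{-N}L,\qquad
|\vp^{(j)}(r)|\le C'\delta^{-j}L\quad(j<N).
\end{equation}
Suppose that
\begin{equation}\label{regular}
v\ge1+1/k\qquad\text{and}\qquad|v-q|\ge1/k.
\end{equation}
Then $\operatorname{dist}(1/v,\T)\ge1/(9v)$, so \eqref{inv}, \eqref{deriv} and
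\eqref{inner} give
\begin{equation}\label{outer}
|\vp^{(N)}(\pm v)|\le Cv^{1-\nu}Y_N+C'v^{-w-N}L,\qquad
|\vp^{(j)}(\pm v)|\le C'v^{-w-j}L\quad(j<N).
\end{equation}
Let $\mathcal E:=\T_0\cup\{\pm1,\pm q\}$. For $p$ as in Lemma \ref{poisson}, we
claim that
\begin{equation*}
R_p:=\sum_{t\in\mathcal E}p(t)\vp_t
\end{equation*}
is small. If $t\in\T\setminus\mathcal E$ and $s\in I$, then $v=|t+s|$ satisfies
\eqref{regular}. As $p(t)=O(|t|^{k-1})$, Lemma \ref{poisson} and \eqref{outer}
give the required bound for $R_p^{(N)}$, and also for $R_p^{(N-1)}$ when $N\ge6$.
For $t\in\mathcal E$, the point $t+1/k$ is covered either by \eqref{inner} with
$\delta=1/k$ or by \eqref{outer}. Hence $|R_p^{(j)}(1/k)|\le C'L$ for $j<N$, and
the remaining bounds follow by integration.

\emph{Step 2.} We next treat $t=\pm q$. Define an operator on $C^\infty(I)$ by
\begin{equation*}
Ug(s):=(q-s)^{-w}g\left(\frac{s}{q(q-s)}\right).
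\end{equation*}
Direct substitution and \eqref{inv} show that
\begin{equation*}
PU=UP^{q^2},\qquad\vp_{-q}=\bar\omega\,U\vp_{1/q},\qquad
\vp_q=\omega\,UP^{2q}\vp_{-1/q}.
\end{equation*}
Since $\vp_{-1/q}=W_{1/q}+(-1)^k\vp_{1/q}$ and $\omega^2=\kappa^2$, we obtain
\begin{align}
Q(P)\vp_{-q}&=\bar\omega\,UQ(P^{q^2})\vp_{1/q},\qquad
Q(P)\vp_q=\omega\,UP^{2q}Q(P^{q^2})\vp_{-1/q},\label{loop1}\\
E(P)W_q&=\bar\omega\,UE(P^{q^2})\left((1-\kappa^2P^{2q})\vp_{1/q}
-(-1)^k\kappa^2P^{2q}W_{1/q}\right).\label{loop2}
\end{align}
By Lemma \ref{divis}, each right side is a linear combination of functions
$UP^by$ with $y\in\{y_{1/q},y_{-1/q},y_*\}$. These are small by \eqref{deriv} and
\eqref{Pbound}, because $q-s\ge1+1/k$ on $I$. So $Q(P)\vp_{\pm q}$ and $E(P)W_q$
are small.

\emph{Step 3.} By \eqref{parity}, $R_{p_0}=p_0(-1)W_1+p_0(-q)W_q$. Applying
$E(P)$ and using \eqref{neutral}, we see that $y_{-1}=E(P)W_1$ is small. For
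$p(t)=t^{k-3}(t^2-1)$ we have $R_p=p(-1/q)W_{1/q}+p(-q)W_q$, so $y_*$ is small.
Finally, for $t_0\in\T_0$, the function $R_{\ell_{t_0}}$ involves only
$\vp_{t_0}$, $\vp_{-1}$ and $\vp_{\pm q}$, and $\ell_{t_0}(t_0)\neq0$. Applying
$Q(P)$, we conclude that $y_{t_0}$ is small.
\end{proof}

For $k=3$ and $N=0$ we now make the constants explicit.

\begin{lemma}\label{explicit}
If $k=3$ and $d\ge24$ is even, then $Y_0\le0.92\,Y_0+C\sigma_0$.
\end{lemma}
\begin{proof}
Here $w\ge12$, $E=1$ and $Q(P)=1-\kappa P$. Thus
$\vp_t(s)=\sum_{b\ge0}\kappa^bP^by_t(s)$ for $s>0$ and $t\in\T_0\cup\{-1\}$. In
the notation of \eqref{inner}, this gives
\begin{equation*}
|\vp(r)|\le\left(1+\frac1{11\delta}\right)Y_0 .
\end{equation*}
Write the elements of $\T$ as $n/3$ with $n$ odd. Let $|n|\ge5$, $|n|\neq9$ and
$s\in I$. The distance from $1/|n/3+s|$ to $\T$ is at least $1/4$ for $n=-5$, at
least $1/6$ for $n=5$, and at least $1/30$ otherwise. Furthermore,
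\begin{equation*}
\left|\frac n3+s\right|\ge\frac{|n|-1}3,\qquad\frac53+s\geq\frac53,\qquad
(1+s)\left|\frac n3+\frac s{1+s}\right|\ge\frac{|n|}3 .
\end{equation*}
Hence \eqref{inv} yields
\begin{equation*}
\|\vp_{-5/3}\|\le0.0432\,Y_0,\quad\|P\vp_{-5/3}\|\le0.003\,Y_0,\quad
\|\vp_{5/3}\|,\|P\vp_{5/3}\|\le0.0034\,Y_0 .
\end{equation*}
For $|n|=7$ and $|n|\ge11$, both $\|\vp_{n/3}\|$ and $\|P\vp_{n/3}\|$ are at most
$\alpha_nY_0$, where $\alpha_n:=\frac{41}{11}(3/(|n|-1))^{12}$, and the sum of
$n^2\alpha_n$ over these $n$ is less than $0.091$. The operator $U$ has norm at
most $(3/8)^{12}<10^{-5}$. So \eqref{loop1} and \eqref{loop2} give
$\|Q(P)\vp_{\pm3}\|\le9\cdot10^{-5}Y_0$ and $\|W_3\|\le7\cdot10^{-5}Y_0$.

Apply Lemma \ref{poisson} with $N=0$ and the polynomials
\begin{equation*}
\frac{n^2-1}8,\qquad\frac{9-n^2}8,\qquad\frac{(n+1)(3-n)}4,\qquad
\frac{(n-1)(n-3)}8 .
\end{equation*}
Up to $O(\sigma_0)$, they express $y_{-1}=W_1$, $y_*=W_{1/3}$,
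$\vp_{1/3}-3\vp_{-1}$ and $\vp_{-1/3}+3\vp_{-1}$ respectively in terms of the
$\vp_{n/3}$ with $|n|\ge5$. The first two are even, and are bounded in absolute
value by $3$ at $n=5$, by $10$ at $n=9$, and by $n^2/8$ for $|n|\geq7$. Therefore,
up to $O(\sigma_0)$,
\begin{equation*}
\|y_{-1}\|,\|y_*\|\le\left(3(0.0432+0.0034)+\tfrac18(0.091)+0.0007\right)Y_0
\le0.152\,Y_0 .
\end{equation*}
The last two are bounded by $8$ at $n=-5$, by $3$ at $n=5$, and by $n^2/3$ for
$|n|\ge7$. Applying $Q(P)$, we find that, up to $O(\sigma_0)$,
\begin{equation*}
\|y_{\pm1/3}\|\le\left(3(0.152)+8(0.0462)+3(0.0068)+\tfrac23(0.091)
+0.0049\right)Y_0\le0.92\,Y_0 .\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{schwartz}}]
Fix $N\ge6$ so large that $C(1+1/k)^{-\nu}\le1/2$ in Lemma \ref{main}, and let
$\rho_n:=n^{w+N+2}$. Then $Y_N\le C'(\|f\|_\rho+\sum_{j<N}Y_j)$. By
\eqref{interp} and Young's inequality, it follows that
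\begin{equation*}
Y_0+\dots+Y_N\le C'(\|f\|_\rho+Y_0).
\end{equation*}
By \eqref{cover} and Lemma \ref{solve}(iii), we have
$M_0+\dots+M_3\le C'(Y_0+\dots+Y_5)$. Since $Y_0\le CM_0$, this proves
\eqref{goal}, and Lemma \ref{reduction} gives the formula.

If $k=3$ and $d\ge24$, Lemma \ref{explicit} shows that
$Y_0\le C'\sigma_0\le C'\|f\|_\rho$. If $k=4$ and $d$ is large, the same follows
from Lemma \ref{main} with $N=0$. In both cases $M_0$ can be omitted on the right
of \eqref{goal}, so we may take $m=0$.
\end{proof}

\section{Formulas of arbitrary order and the relations among the samples}
\label{arbitrary}
Now let $k\ge3$ and $d\geq1$ be arbitrary. We accept the loss of derivatives at
$t=\pm1$ and estimate all the derivatives together, using the weights
\begin{equation*}
\Omega_N:=\exp\left(\frac{\nu^2}{32k}\right),\qquad
\Lambda_N:=\exp\left(\frac{\nu}{8k}\right)\qquad(\nu=w+2N).
\end{equation*}

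\begin{lemma}\label{weighted}
Suppose that
\begin{equation*}
K:=\sup_{N\ge0}\ \Omega_N^{-1}\max(M_N,\Lambda_N^2\sigma_N)
\end{equation*}
is finite. There is a number $\nu_0$, depending only on $k$, such that
$M_N\le\frac12K\Omega_N$ whenever $\nu\ge\nu_0$.
\end{lemma}
\begin{proof}
Fix $N$ with $\nu$ large, write $\Lambda=\Lambda_N$, and scale $f$ so that
$K\Omega_N=1$. Then
\begin{equation}\label{upper}
M_{N+i}=O(\Lambda^i),\qquad\sigma_{N+i}=O(\Lambda^{i-2})\qquad(0\le i\le3).
\end{equation}
For $1\le l\le N$ we have $l\le\nu/2$, and so
\begin{equation*}
M_{N-l}\le\exp\left(-\frac{l(\nu-l)}{8k}\right)\le2\Lambda^{-1-(l-1)/4}.
\end{equation*}
The coefficient $\binom Nj(w+j)_{N-j}$ in \eqref{deriv} is at most $\nu^{2l}$,
where $l=N-j$, and
\begin{equation}\label{lower}
\sum_{l=1}^N\nu^{2l}M_{N-l}=O(\nu^2\Lambda^{-1}).
\end{equation}
Hence \eqref{inv} gives $|\vp^{(N)}(t)|\le2|t|^{-\nu/2}$ for $|t|\ge1$. Since
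$(1+1/k)^{-\nu/2}\le\Lambda^{-2}$,
\begin{equation}\label{far}
\sum_{t\in\T,\ |t|>1}|t|^{k-1}\|\vp_t^{(N)}\|=O(\Lambda^{-2}).
\end{equation}
In the same way, the sum with $N+1$ in place of $N$ is $O(\Lambda^{-1})$. Lemma
\ref{poisson} with $p=p_0$ therefore shows that $W_1^{(N)}$ and $W_1^{(N+1)}$ are
both $O(\Lambda^{-1})$.

Put $g:=\vp_{-1}^{(N)}$ and $s_1:=s/(1+s)$. Differentiating \eqref{neutral} $N$
times and using \eqref{deriv} and \eqref{lower}, we get
\begin{equation}\label{first}
g(s)-\kappa(1+s)^{-\nu}g(s_1)=O(\nu^2\Lambda^{-1}).
\end{equation}
We claim that
\begin{equation}\label{claim}
\|g\|=O(\nu^4\Lambda^{-1/8}).
\end{equation}
Let $s_0:=\Lambda^{-7/8}$. If $|g|$ attains its maximum at some $s\ge s_0$, then
\eqref{first} gives $\|g\|\le(1+s_0)^{-1}\|g\|+O(\nu^2\Lambda^{-1})$, which
implies \eqref{claim}. So it suffices to bound $g(s)$ for $0\le s\le s_0$.

Suppose that $\kappa\neq1$. By \eqref{upper},
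$(1+s)^{-\nu}g(s_1)=g(s)+O(\nu s+s^2\Lambda)$. Thus \eqref{first} gives
$(1-\kappa)g(s)=O(\nu^2\Lambda^{-3/4})$. This is enough, as $\kappa^8=1$.

Suppose that $\kappa=1$. Differentiating \eqref{neutral} $N+1$ times and keeping
the two highest terms of \eqref{deriv}, we obtain
\begin{equation*}
g'(s)-\frac{g'(s_1)}{(1+s)^{\nu+2}}+(N+1)(w+N)\frac{g(s_1)}{(1+s)^{\nu+1}}
=O(\nu^4\Lambda^{-1}).
\end{equation*}
By Taylor's formula and \eqref{upper},
\begin{align*}
(1+s)^{-\nu-2}g'(s_1)&=g'(s)-(\nu+2)sg'(s)-s^2g''(s)
+O(\nu^2s^2\Lambda+\nu s^3\Lambda^2+s^4\Lambda^3),\\
(1+s)^{-\nu-1}g(s_1)&=g(s)+O(\nu s+s^2\Lambda).
\end{align*}
With $\vartheta:=s\,d/ds$, it follows that on $[0,s_0]$,
\begin{align*}
(\vartheta+N+1)(\vartheta+w+N)g
&=s^2g''+(\nu+2)sg'+(N+1)(w+N)g\\
&=O(\nu^4\Lambda^{-1/2}).
\end{align*}
For $\beta\ge1$, every smooth function $h$ satisfies
$h(s)=\int_0^1x^{\beta-1}((\vartheta+\beta)h)(xs)\,dx$. Using this twice gives
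$g=O(\nu^4\Lambda^{-1/2})$ on $[0,s_0]$. This proves \eqref{claim}.

Now Lemma \ref{poisson} with $p=\ell_{t_0}$, together with \eqref{far}, extends
the bound \eqref{claim} to $\vp_{t_0}^{(N)}$ for all $t_0\in\T_0$. By
\eqref{cover}, $M_N=O(\nu^4\Lambda^{-1/8})$, and this is at most $1/2$ for large
$\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{general}}]
Let $\mathcal V$ be the space defined by \eqref{decay}, and let
$\rho_n:=\exp(\frac94k\log^2n)$. For $f\in\mathcal V$ and $j<k$, inequality
\eqref{interp} on $[r,r+1]$ with $L=20k$ gives
$f^{(j)}(r)=O_f(\exp(-\frac{19}2k\log^2r))$. Hence
$\rho_nf^{(j)}(\sqrt{kn})\to0$. For an eigenfunction $f\in\mathcal V$, completing
the square in $\log u$ and in $\log n$ shows that
\begin{equation*}
M_N=O_f\left(\pi^Ne^{(w+N)^2/(10k)}\right),\qquad
\sigma_N\le C\nu^k\pi^Nk^{w+N}e^{(w+N+2)^2/(9k)}\|f\|_\rho .
\end{equation*}
Since $\Omega_N\ge e^{N^2/(8k)}$, we see that $K$ is finite and that
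$\Lambda_N^2\sigma_N\le C'\Omega_N\|f\|_\rho$, uniformly in $N$. Lemma
\ref{weighted} therefore gives
\begin{equation*}
K\le C'\|f\|_\rho+\sum_{w+2N<\nu_0}M_N .
\end{equation*}
Fix an integer $N_0\ge\max(3,\nu_0)$. Then
\begin{equation*}
M_0+\dots+M_{N_0}\le C'K\le C'(\|f\|_\rho+M_0+\dots+M_{N_0-1}),
\end{equation*}
and \eqref{interp} yields \eqref{goal}. If $w\ge\nu_0$, the sum in the bound for
$K$ is empty, so $M_0$ can be omitted on the right of \eqref{goal}. Lemma
\ref{reduction} completes the proof.
\end{proof}

For the last theorem we use a generating function on the upper half-plane, as is
done in \cite{rv,ckmrv} for $k\le2$.

\begin{proof}[Proof of Theorem \textup{\ref{relations}}]
By \eqref{gauss}, the space in question is stable under the interchange of $c$
and $\tilde c$. So we may assume that $\tilde c=-\epsilon c$ with a fixed
$\epsilon=\pm1$, and define $\kappa$ as before. Let
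\begin{equation*}
A(\tau):=\sum_{n\geq1}\sum_{j<k}c_{n,j}
\frac{\partial^j}{\partial r^j}e^{\pi i\tau r^2}\Big|_{r=\sqrt{kn}}
\qquad(y:=\Im\tau>0).
\end{equation*}
The behaviour of $A$ as $y\to\infty$ determines the $c_{n,j}$, and the hypothesis
says that
\begin{equation}\label{Ainv}
A(\tau)=\epsilon(-i\tau)^{-w}A(-1/\tau).
\end{equation}
Since $n^{1/4}-ny=O(y^{-1/3})$ whenever it is positive, the norm
\begin{equation*}
B:=\sup\left\{|A(\tau)|e^{-1/\sqrt y}:\ \tau\in\mathcal D\right\},\qquad
\mathcal D:=\{|\Re\tau|\le1,\ 0<y\le1\},
\end{equation*}
is finite. We can write $A(\tau)=\sum_{l<k}\tau^lA_l(\tau)$, where each $A_l$ has
period $2/k$ and tends to $0$ as $y\to\infty$. The values $A_l(\tau)$ are
recovered by a Vandermonde system from the values of $A$ at $k$ consecutive
points of $\tau+\frac2k\mathbb Z$. Doing this in $\mathcal D$, and using the
maximum principle for $y>1$, we obtain
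\begin{equation}\label{global}
|A(\tau)|\le CB(1+|\tau|)^ke^{1/\sqrt y}\qquad(y>0).
\end{equation}

Put $\theta:=1-1/(4k)$. We shall prove that
\begin{equation}\label{gain}
|A(\tau)|\le C'By^{-C'}e^{\theta/\sqrt y}\qquad(\tau\in\mathcal D).
\end{equation}
It then follows that the supremum defining $B$ is attained on a compact set
independent of $A$. By \eqref{global} and Montel's theorem, the unit ball for the
norm $B$ is totally bounded, and so the space is finite-dimensional.

If $|\tau|\le\theta$, then \eqref{gain} follows from \eqref{Ainv} and
\eqref{global}, since $\Im(-1/\tau)=y/|\tau|^2$. It is trivial when $y$ is
bounded below. Thus it holds on
\begin{equation*}
\mathcal D_0:=\{\tau\in\mathcal D:\ |\tau-1|\geq1/(2k),\ |\tau+1|\ge1/(2k)\}.
\end{equation*}
As $\overline{A(-\bar\tau)}$ is a function of the same kind as $A$, only the
points $\tau=-1+s$ with $\Re s\ge0$ and $|s|<1/(2k)$ remain.

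The $k$th difference of $A$ with step $2/k$ is zero. Therefore
$A(-1+s)+(-1)^kA(1+s)$ is a linear combination of the values $A(t+s)$ with
$t\in\T_0$, and $|t+s|\le\theta$ when $|s|\le1/k$. Put $z:=-1/s$ and
$G(z):=z^{-w}A(-1+s)$, so that $y=\Im z/|z|^2$ and $|z|\le1/y$. Applying
\eqref{Ainv} to $A(1+s)$, we find that $H(z):=G(z)+\kappa G(z-1)$ satisfies
\begin{equation}\label{Hbound}
|H(z)|\le C'By^{-C'}e^{\theta/\sqrt y}\qquad(|z|\ge k).
\end{equation}
It suffices to prove the same bound for $G(z)$ when $\Re z\le0$ and $|z|>2k$.

First let $|\Re z|\le1/2$ and $\Im z\ge k+1$. Write $-\kappa=e^{2\pi i\alpha}$
with $0\le\alpha<1$, and set
\begin{equation*}
J(\zeta):=\frac{e^{2\pi i\alpha(z-\zeta)}}{1-e^{2\pi i(z-\zeta)}}.
\end{equation*}
Then $J(\zeta-1)=-\kappa J(\zeta)$, and $J$ has residue $1/(2\pi i)$ at $z$. We
integrate $GJ$ around the half-strip $|\Re(\zeta-z)|\le1/2$, $\Im\zeta\ge k$. This
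is allowed, as $J$ decays exponentially there, while $G$ grows subexponentially by
\eqref{global}. With $\zeta_0:=\Re z+\frac12+ik$, we get
\begin{equation*}
G(z)=\int_{\zeta_0-1}^{\zeta_0}G(\zeta)J(\zeta)\,d\zeta
+\int_{\zeta_0}^{\zeta_0+i\infty}H(\zeta)J(\zeta)\,d\zeta .
\end{equation*}
The first integral is at most $C'B$ in absolute value. In the second, with
$v:=\Im\zeta$, we have
\begin{equation*}
|H(\zeta)|\le C'Bv^{C'}e^{\theta\sqrt v},\qquad
|J(\zeta)|\le\min\left(1,e^{-2\pi(1-\alpha)(v-\Im z)}\right).
\end{equation*}
Hence $|G(z)|\le C'B(\Im z)^{C'}e^{\theta\sqrt{\Im z}}$. Since $\Im z\le1/y$,
this is the required bound.

For a general $z$ with $\Re z\le0$ and $|z|>2k$, use
$G(z)=\bar\kappa(H(z+1)-G(z+1))$ to replace $z$ by $z+1$, and repeat this as long
as $\Re z<-1/2$ and $|z|>2k$. There are at most $2/y$ steps. Each of them
increases $y$ and keeps $|z|\ge2k-1$, so that \eqref{Hbound} applies. At the end,
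either $|\Re z|\le1/2$ and $\Im z\ge k+1$, or $-1-1/z\in\mathcal D_0$. The bound is
already known in both cases. This proves \eqref{gain}.
\end{proof}

\section{Concluding remarks and open questions}\label{cr}
The coefficients in \eqref{formula} come from the Hahn--Banach theorem, and we
have proved nothing about their dependence on $x$. For $k=1$ and $k=2$ they are
explicit integrals of modular forms. It would be interesting to have a concrete
representation of them for some $k\ge3$.

In small dimensions our argument does not determine the number $m$ of extra radii.
In particular, it does not decide whether the conditions at the origin, which are
part of the question in \cite{ckmrv}, eliminate the finite-dimensional space of
Corollary \ref{unique}.

Finally, the proof of Theorem \ref{schwartz} uses its hypotheses in two places. If
$k=3$ and $d$ is odd, then $1-\kappa X$ does not divide $1-\kappa^2X^6$, and the
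cancellation in \eqref{loop2} does not take place. If $k\ge5$, then the reciprocal
of $1-2/k\in\T_0$ does not belong to $\T$, so the singularities allowed by
\eqref{inner} are no longer confined to the terms $t\in\mathcal E$ in Lemma
\ref{main}. In these cases we make no claim about Schwartz functions that fail to
satisfy \eqref{decay}.

\begin{thebibliography}{99}
\bibitem{bhmrv}
A.~Bakan, H.~Hedenmalm, A.~Montes-Rodr\'iguez, D.~Radchenko and M.~Viazovska,
\emph{Fourier uniqueness in even dimensions}, Proc. Natl. Acad. Sci. USA
\textbf{118} (2021), e2023227118.

\bibitem{brs}
A.~Bondarenko, D.~Radchenko and K.~Seip, \emph{Fourier interpolation with zeros
of zeta and $L$-functions}, Constr. Approx. \textbf{57} (2023), 405--461.

\bibitem{ckmrv}
H.~Cohn, A.~Kumar, S.~D.~Miller, D.~Radchenko and M.~Viazovska, \emph{Universal
optimality of the $E_8$ and Leech lattices and interpolation formulas}, Ann. of
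Math. (2) \textbf{196} (2022), 983--1082.

\bibitem{hecke}
E.~Hecke, \emph{\"Uber die Bestimmung Dirichletscher Reihen durch ihre
Funktionalgleichung}, Math. Ann. \textbf{112} (1936), 664--699.

\bibitem{hm}
H.~Hedenmalm and A.~Montes-Rodr\'iguez, \emph{Heisenberg uniqueness pairs and the
Klein--Gordon equation}, Ann. of Math. (2) \textbf{173} (2011), 1507--1527.

\bibitem{kulikov}
A.~Kulikov, \emph{Fourier interpolation and time-frequency localization},
J. Fourier Anal. Appl. \textbf{27} (2021), Paper No.~58.

\bibitem{kns}
A.~Kulikov, F.~Nazarov and M.~Sodin, \emph{Fourier uniqueness and non-uniqueness
pairs}, arXiv:2306.14013.

\bibitem{ly}
A.~Lasota and J.~A.~Yorke, \emph{On the existence of invariant measures for
piecewise monotonic transformations}, Trans. Amer. Math. Soc. \textbf{186}
(1973), 481--488.

\bibitem{rv}
D.~Radchenko and M.~Viazovska, \emph{Fourier interpolation on the real line},
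Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{129} (2019), 51--81.

\bibitem{stoller}
M.~Stoller, \emph{Fourier interpolation from spheres}, Trans. Amer. Math. Soc.
\textbf{374} (2021), 8045--8079.
\end{thebibliography}
\end{document}
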